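\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{assump}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}
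\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\bU}{\mathbf U}\newcommand{\bO}{\boldsymbol\Omega}
\newcommand{\sE}{\mathsf E}\newcommand{\sN}{\mathsf N}
\newcommand{\uW}{u^\e_{\mathrm{Wh}}}

\title{Validity of Whitham's modulation theory for the logarithmic\\ and other non-integrable nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We justify Whitham's modulation equations for genuinely periodic waves of the semiclassical nonlinear Schr\"odinger equation, without integrability. In dimension one, every smooth solution of the modulation system whose values are stable waves is followed by an open set of exact solutions, with an error $O(\e)$ in $L^\infty$, for as long as it stays smooth. For analytic modulations, exact solutions exist on a time interval independent of $\e$ in every dimension, with no stability or hyperbolicity assumption. We check that the waves of small, $\e$-independent amplitude of the defocusing logarithmic equation are stable.
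\end{abstract}

\section{Introduction}

\subsection{Setting}

This paper concerns the limit $\e\to0$ in
\begin{equation}\label{eq:nls}
i\e\partial_tu^\e+\frac{\e^2}2\Delta u^\e=f(|u^\e|^2)u^\e,\qquad x\in\R^d,
\end{equation}
where $f$ is real analytic on $(0,\infty)$. The main example is the logarithmic equation (logNLS), for which $f(\rho)=\lambda\ln\rho$ with $\lambda\neq0$.

A WKB state has a slowly varying modulus, and this structure is not expected to outlive the smooth solution of the limiting Euler system. At later times $u^\e$ should resemble, near each point, a periodic travelling wave with wavelength of order $\e$ and amplitude of order one. The parameters of this wave should obey the averaged equations introduced by G.~B.~Whitham in 1965 \cite{Wh}. The theory of dispersive shock waves rests on this prediction \cite{GP,EH}. We prove that Whitham's equations do govern exact solutions of \eqref{eq:nls}.

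\subsection{WKB analysis and modulation theory}

For WKB states there are two classical frameworks. P.~G\'erard \cite{Ge} treated analytic data, with no sign condition on $f'$. E.~Grenier \cite{Gr} treated Sobolev data when $f'>0$, up to the first singularity of the Euler system. For logNLS, the Sobolev theory is due to R.~Carles and A.~Nouri \cite{CN}. The analytic theory is due to G.~Ferriere \cite{Fe}, whose paper is our starting point. Theorems \ref{th:smooth} and \ref{th:analytic} below are the counterparts of these two theories for modulated periodic waves.

Formal expansions around such waves go back to J.~C.~Luke \cite{Lu}. For integrable equations, inverse scattering gives the small dispersion limit \cite{LL,DVZ,JLM}. Outside this case, the nonlinear validity results for Hamiltonian equations that we know concern plane waves, whose profile is a single exponential, and coupled systems of these \cite{DS,BKS,BKZ}. A change of gauge then makes the linearized operator constant in space. For genuinely periodic waves, the link between the modulation system and the Bloch spectrum is well understood \cite{BNR,BMR,AR}, and the linearized KdV dynamics is described in \cite{Ro}. Nonlinear results are available for dissipative equations \cite{DSSS,JNRZ}, where diffusion controls the error. G.~Lebeau \cite{Le} used expansions of the same kind, with analytic data, for supercritical wave equations. To our knowledge, Theorem \ref{th:smooth} is the first justification of Whitham's system for smooth modulations of genuinely periodic waves of a non-integrable Hamiltonian equation.

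\subsection{Periodic waves}

We identify $\C$ with $\R^2$ and write $J$ for the multiplication by $i$. When a real-linear problem is complexified, $J$ remains a $2\times2$ matrix and $i$ is the new scalar. For functions on $\T=\R/2\pi\Z$, $\langle\cdot\rangle$ is the mean value and $(U,V)=\Re\langle U\overline V\rangle$. We set
\[
D=-J\partial_y,\qquad K_1=1,\qquad K_2=D,\qquad g(U)=f(|U|^2)U .
\]
Given $\kappa=(p,k)\in\R^d\times\R^d$ and $\Omega=(\mu,\omega)\in\R^2$, let $P=p+kD$. The function $e^{i(p\cdot x-\mu t)/\e}U((k\cdot x-\omega t)/\e)$ solves \eqref{eq:nls} if and only if
\[
\cE(U,\Omega,\kappa)\coloneqq(\mu+\omega D)U-\tfrac12P\cdot PU-g(U)=0 .
\]
The linearized operator $\cL=-\mu-\omega D+\frac12P\cdot P+g'(U)$ is symmetric. It annihilates $JK_1U=JU$ and $JK_2U=\partial_yU$. We label the waves by $\kappa$ and by the two actions $I_a=(K_aU,U)$.

\begin{assump}\label{ass:waves}
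On an open set $\cO$ of parameters $w=(I,\kappa)$ with $k\ne0$, there is a map $w\mapsto(U_w,\Omega_w)$, analytic with values in $H^\sigma(\T)\times\R^2$ for every $\sigma$, such that:
\begin{itemize}
\item $\cE(U_w,\Omega_w,\kappa)=0$, $(K_aU_w,U_w)=I_a$, $U_w(-y)=\overline{U_w(y)}$, and $U_w$ does not vanish;
\item $JU_w$ and $\partial_yU_w$ are linearly independent;
\item if $\cL_wV=\sum_a\dot\Omega_aK_aU_w$ and $(V,K_aU_w)=0$ for $a=1,2$, with $V\in H^2(\T)$ and $\dot\Omega\in\R^2$, then $\dot\Omega=0$ and $V\in\operatorname{span}(JU_w,\partial_yU_w)$.
\end{itemize}
\end{assump}

The last item is the usual nondegeneracy condition. Whitham's system reads
\begin{equation}\label{eq:wh}
\partial_tI_a+\divg\,(PU_w,K_aU_w)=0,\qquad \partial_t\kappa+\nabla\Omega_w=0 .
\end{equation}
We abbreviate it as $\partial_tw+\divg\cF(w)=0$. Let $F'=f$, and let $H(w)=\frac12(PU_w,PU_w)+\langle F(|U_w|^2)\rangle$ be the averaged energy. Differentiating $H$ and using $\cE=0$ shows that the two fluxes in \eqref{eq:wh} are $\partial_\kappa H$ and $\partial_IH$.

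\subsection{Transformation of the equation}

Let $S=(\phi,\theta)$ be two real phases, and put $\kappa=\nabla S$ and $\Omega=-\partial_tS$. Substituting $u=e^{i\phi/\e}U(t,x,\theta/\e)$ in \eqref{eq:nls}, with $U$ periodic in its last argument, leaves the residual $e^{i\phi/\e}\mathcal R(t,x,\theta/\e)$, where
\begin{equation}\label{eq:two}
\mathcal R=\cE(U,\Omega,\kappa)+\e J\cT U,\qquad \cT=\cT_0-\tfrac\e2J\Delta,\qquad \cT_0=\partial_t+P\cdot\nabla+\tfrac12\divg P .
\end{equation}
In \eqref{eq:two}, $\nabla$ and $\Delta$ act on $x$ with $y$ fixed.

\subsection{Main results}

\begin{assump}\label{ass:mod}
The function $w^0=(I^0,\nabla S)$ solves \eqref{eq:wh} on $[0,T]\times\R^d$, with $\partial_tS=-\Omega_{w^0}$. It takes its values in a compact set $\cK\subset\cO$, and $\nabla w^0\in\mathcal C([0,T];H^\infty)$.
\end{assump}

No smallness is required of $w^0$, and in dimension one it may have different limits at $\pm\infty$. Whitham's approximation is
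\[
\uW(t,x)=e^{i\phi(t,x)/\e}\,U_{w^0(t,x)}\big(\theta(t,x)/\e\big).
\]

\subsubsection{Main result for smooth modulations}

Let $d=1$ and $k>0$. For $\xi\in\R/\Z$, let $\cA_{w,\xi}$ be the operator $-J\cL_w$ acting on $\C^2$-valued functions with $W(y+2\pi)=e^{2\pi i\xi}W(y)$. The \emph{energy} of such a function is $\int_0^{2\pi}\cL_wW\cdot\overline W$.

\begin{assump}\label{ass:stab}
For every $w\in\cO$, the matrix $\cF'(w)$ has four distinct real eigenvalues, and every eigenfunction of $\cA_{w,\xi}$, with an eigenvalue $\zeta$ such that $(\zeta,\xi)\ne(0,0)$, has non-zero energy.
\end{assump}

An eigenfunction with $\Re\zeta\neq0$ has zero energy, so this assumption implies spectral stability. It is Krein's condition of strong stability, and it allows energies of both signs. Strict hyperbolicity gives local solutions of \eqref{eq:wh} for all smooth data as in Assumption \ref{ass:mod}. We write $\|v\|_{H^1_\e}=\|v\|_{L^2}+\|\e\partial_xv\|_{L^2}$.

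\begin{theorem}\label{th:smooth}
Let $d=1$ and $N\ge5$. Under Assumptions \ref{ass:waves}, \ref{ass:mod} and \ref{ass:stab}, there are $C,\e_0>0$ and, for $\e\le\e_0$, a function $u_N^\e$ with $\|u_N^\e-\uW\|_{L^\infty([0,T]\times\R)}\le C\e$ and with the following property. If
\[
\|u^\e_{\rm in}-u_N^\e(0)\|_{H^1_\e}\le\e^4,
\]
then the solution $u^\e\in u^\e_N+\mathcal C H^1$ of \eqref{eq:nls} with datum $u^\e_{\rm in}$ exists on the whole of $[0,T]$, stays away from zero, and satisfies
\[
\sup_{[0,T]}\|u^\e-u_N^\e\|_{H^1_\e}\le C\Big(\e^{-1}\|u^\e_{\rm in}-u_N^\e(0)\|_{H^1_\e}+\e^{N-2}\Big).
\]
Moreover,
\begin{equation}\label{eq:main}
\|u^\e-\uW\|_{L^\infty([0,T]\times\R)}\le C\e .
\end{equation}
\end{theorem}

The function $u_N^\e$ is $\uW$ with finitely many correctors. Note that \eqref{eq:main} controls the wave function itself, both phases included.

\subsubsection{Main result for analytic modulations}

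\begin{theorem}\label{th:analytic}
Let $d\ge1$, and let Assumptions \ref{ass:waves} and \ref{ass:mod} hold. Suppose that $w^0$ extends to a bounded holomorphic function on $\{|t|<r_0,\ |\Im x|<r_0\}$, with $|\nabla_{t,x}w^0|\le C(1+|\Re x|)^{-d}$. Then there are $T_1,C>0$ such that, for all small $\e$, \eqref{eq:nls} has a classical solution on $[0,T_1]\times\R^d$ with
\[
\|u^\e-\uW\|_{L^\infty([0,T_1]\times\R^d)}\le C\e .
\]
\end{theorem}

Here the waves may be unstable and \eqref{eq:wh} need not be hyperbolic. The Cauchy--Kovalevskaya theorem provides such a $w^0$ for initial data which are bounded and holomorphic in a strip, with the same decay of the gradient.

\subsubsection{Waves which satisfy the assumptions}

Write $I=(\rho,A)$, $c^2=\rho f'(\rho)$, $b=|k|^2/4$ and $\varpi(\rho,k)=|k|\sqrt{c^2+b}$. When $d=1$ and $c^2>0$, set
\begin{equation}\label{eq:index}
\mathfrak h=\frac{k^2}{8\rho(c^2+b)}\Big(\rho^3f'''-4c^2-\frac{(\rho^2f''+3c^2)^2}{3b}\Big)+\frac{2k\varpi_k\varpi_\rho+\rho\varpi_\rho^2+f'k^2}{\varpi_k^2-c^2}.
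\end{equation}

\begin{theorem}\label{th:small}
Let $\Sigma$ be a bounded open set of pairs $(\rho,k)$, on whose closure $\rho>0$, $k\neq0$ and $c^2+b>0$. For $A_0>0$ small, Assumption \ref{ass:waves} holds on $\cO=\{(\rho,k)\in\Sigma,\ p\in\R^d,\ 0<A<A_0\}$. If $d=1$ and $k$, $c^2$, $\mathfrak h$ are positive on $\overline\Sigma$, then Assumption \ref{ass:stab} holds as well.
\end{theorem}

For logNLS with $\lambda>0$, formula \eqref{eq:index} gives
\[
\mathfrak h=\frac{\lambda^2(6\lambda+7b)}{3\rho(\lambda+b)(3\lambda+4b)}>0 ,
\]
so Theorem \ref{th:smooth} applies at every density and every wave number. For a general $f$ with $f'>0$, one finds $\mathfrak h\to(\rho^2f''+3c^2)^2/(6\rho c^2)$ as $k\to0$. Hence the theorem applies to small long waves whenever the Euler system is genuinely nonlinear. The amplitude does not depend on $\e$, and $\rho$, $p$, $k$ may vary by amounts of order one.

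\subsubsection{Semiclassical limit}

We have $\uW=\sum_n\widehat U_{w^0}(n)e^{i(\phi+n\theta)/\e}$ and $\nabla\theta\neq0$. This gives at once the following consequence.

\begin{cor}
In Theorems \ref{th:smooth} and \ref{th:analytic}, $|u^\e|^2$ converges weakly to $I_1^0$, and the Wigner measure of $u^\e(t)$ is $\sum_{n\in\Z}|\widehat U_{w^0}(n)|^2\,\mathrm dx\otimes\delta_{\xi=p+nk}$.
\end{cor}

\begin{rem}
For logNLS, the kinetic equation formally attached to the Wigner measure is the Vlasov equation with force $-\lambda\nabla\ln\rho$, see \cite{CN,Fe2}. In general, the measure above solves no Vlasov equation with a continuous force $\mathsf F(t,x)$. Indeed, for $d=1$, each beam with $\widehat U_{w^0}(n)\neq0$ would satisfy $\partial_t(p+nk)+(p+nk)\partial_x(p+nk)=\mathsf F$. This relation is quadratic in $n$, so three beams force $\partial_xk=0$. For the waves of Theorem \ref{th:small} with $c^2\ne0$, the beams $n=0,\pm1$ are all present.
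\end{rem}

\begin{rem}
Our data already oscillate, and they are prepared to order $\e^4$. We do not describe the birth of the oscillations from a WKB state. Nor do we treat the two edges of a dispersive shock, where the amplitude or the wave number vanishes. Theorem \ref{th:smooth} is one-dimensional because periodic waves tend to be transversally unstable \cite{AR}.
\end{rem}

\subsection{Outline}

Section \ref{sec:scheme} constructs approximate solutions by an iterative scheme. Section \ref{sec:stab} contains the main point, a linear estimate over $1/\e$ periods in time. Two obstacles stand in its way: the energy is indefinite, and the two symmetries create Jordan blocks, which an $O(\e)$ perturbation could split by $\sqrt\e$. We remove the blocks by treating the phases as extra unknowns, as is done for dissipative systems in \cite{DSSS,JNRZ}. We then correct the energy mode by mode, and quantize the resulting symmetrizer in the manner of difference schemes \cite{LN}. Theorem \ref{th:analytic} is proved in Section \ref{sec:analytic}, and Theorem \ref{th:small} in Section \ref{sec:small}.

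\section{Approximate solutions}\label{sec:scheme}

\subsection{The cell problem}

The map $U\mapsto U^\star$, $U^\star(y)=\overline{U(-y)}$, is an orthogonal involution. It commutes with $D$ and $g$, and anticommutes with $J$. We call $U$ \emph{symmetric} if $U^\star=U$. If $U$ and $V$ are symmetric, then $(U,JV)=0$. For any $U$ and any real polynomials $Q_1,Q_2$, we also have
\begin{equation}\label{eq:orth}
(Q_1(D)U,JQ_2(D)U)=0,\qquad (\cE(U,\Omega,\kappa),JK_aU)=0 .
\end{equation}

\begin{lem}\label{lem:cell}
Let $\sigma\ge1$. For $w$ near $\cK$ and $G$ small in $H^\sigma(\T)$, the system
\begin{equation}\label{eq:cell}
\cE(\bU,\bO,\kappa)+G=\sum_a\beta_aJK_aU_w,\qquad (K_a\bU,\bU)=I_a,\qquad(\bU,JK_aU_w)=0
\end{equation}
has a unique solution $(\bU,\bO,\beta)\in H^{\sigma+2}\times\R^2\times\R^2$ near $(U_w,\Omega_w,0)$. It extends to a bounded holomorphic function of $(w,G)$ on a uniform complex neighbourhood of $\cK\times\{0\}$. Changing $G$ into $G^\star$ changes $\bU$ into $\bU^\star$ and leaves $\bO$ unchanged.
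\end{lem}

\begin{proof}
At $G=0$, the linearization with respect to $(\bU,\bO,\beta)$ is Fredholm of index zero, because $k\ne0$. Let $(V,\dot\Omega,\dot\beta)$ belong to its kernel. Pairing the first equation with $JK_aU_w$ gives $\dot\beta=0$. Assumption \ref{ass:waves} then gives $\dot\Omega=0$ and $V\in\operatorname{span}(JK_aU_w)$, and the last equation gives $V=0$. The analytic implicit function theorem applies. The symmetry follows from uniqueness.
\end{proof}

\subsection{Setting of the scheme}

Let $w$ and $G$ be functions of $(t,x)$, and let $\bU,\bO,\beta$ be given by Lemma \ref{lem:cell}. Define $\cF(w,G)$ by replacing $(U_w,\Omega_w)$ with $(\bU,\bO)$ in the fluxes of \eqref{eq:wh}. Let $B$ be the flux whose $I_a$-component is $(-J\nabla\bU,K_a\bU)$ and whose $\kappa$-component is zero. We aim at solving
\begin{equation}\label{eq:exact}
G=\e J\cT\bU,\qquad \partial_tw+\divg\big(\cF(w,G)+\e B\big)=0 .
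\end{equation}
Pair the first equation of \eqref{eq:cell} with $JK_a\bU$. Using \eqref{eq:orth}, we obtain
\begin{equation}\label{eq:beta}
\sum_{a'}\beta_{a'}(JK_{a'}U_w,JK_a\bU)=(G-\e J\cT\bU,JK_a\bU)+\frac\e2\Big(\partial_tI_a+\divg\,(P\bU-\e J\nabla\bU,K_a\bU)\Big).
\end{equation}
The matrix on the left is invertible. Thus \eqref{eq:exact} forces $\beta=0$, and the residual \eqref{eq:two} then vanishes.

Write $w=w^0+z$ and $X=(z,G)$. Let $\mathcal GR$ be the solution of the linearized Whitham system
\[
\partial_tz+\divg(\cF'(w^0)z)=\divg R,\qquad z(0)=0 .
\]
Fixed points of the following map solve \eqref{eq:exact}:
\begin{equation}\label{eq:Phi}
\Phi(X)=\big(\mathcal GR(X),\ \e J\cT\bU\big),\qquad R(X)=\cF(w^0)+\cF'(w^0)z-\cF(w,G)-\e B .
\end{equation}
We iterate $X_{n+1}=\Phi(X_n)$, starting from $X_1=(0,G_1)$ with $G_1=\e J\cT_0U_{w^0}$.

In this section, $O(\varrho)$ denotes a bound $C\varrho$ in every space $\mathcal C^m([0,T];H^m(\R^d))$. Profiles take their values in $H^\sigma(\T)$, where $\sigma$ is fixed and as large as needed. We have $G_1=O(\e)$ and $G_1^\star=-G_1$. By Lemma \ref{lem:cell}, $\bO(w^0,\cdot)$ and $\cF(w^0,\cdot)$ take the same values at $G$ and $G^\star$, so their differentials at $0$ vanish on $G_1$. Moreover, $B=0$ when $\bU$ is symmetric. Therefore
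\begin{equation}\label{eq:first}
R(X_1)=O(\e^2),\qquad \e J\cT\bU(X_1)-G_1=O(\e^2),\qquad\bO(X_1)-\Omega_{w^0}=O(\e^2).
\end{equation}

\begin{lem}\label{lem:res}
Suppose that $z(0)=0$, $X-X_1=O(\e^2)$ and $\Phi(X)-X=O(\varrho)$, with $\varrho\le\e^2$. Set $U^\e=\bU$ and $S^\e=(\phi^\e,\theta^\e)=S(0)-\int_0^t\bO$. Then
\[
U^\e-U_{w^0}=O(\e),\qquad S^\e-S=O(\e^2),
\]
and the residual \eqref{eq:two} of $(U^\e,S^\e)$ is $O(\varrho)$.
\end{lem}

\begin{proof}
The first two bounds follow from \eqref{eq:first}. Write $\Phi(X)=(z',G')$. Then $G-\e J\cT\bU=G-G'=O(\varrho)$, and
\[
\partial_tw+\divg\big(\cF(w,G)+\e B\big)=\partial_t(z-z')+\divg\big(\cF'(w^0)(z-z')\big)=O(\varrho).
\]
The $I$-components of this identity and \eqref{eq:beta} give $\beta=O(\varrho)$. Its $\kappa$-component, integrated in time, gives $\nabla S^\e-\kappa=O(\varrho)$. It remains to insert these bounds in \eqref{eq:cell}.
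\end{proof}

\subsection{Convergence of the scheme for smooth modulations}

\begin{prop}\label{prop:approx}
Under the hypotheses of Theorem \ref{th:smooth}, there is a pair $(U^\e,S^\e)$ as in Lemma \ref{lem:res} with residual $O(\e^N)$.
\end{prop}

\begin{proof}
By strict hyperbolicity, $\mathcal G$ maps $O(\varrho)$ to $O(\varrho)$. Hence $X_2-X_1=O(\e^2)$ by \eqref{eq:first}. Let $X,\tilde X$ be $O(\e)$, with $X-\tilde X=O(\varrho)$ and $G-\tilde G=O(\varrho')$. By \eqref{eq:Phi}, the $G$-component of $\Phi(X)-\Phi(\tilde X)$ is $O(\e\varrho)$, and its $z$-component is $O(\e\varrho+\varrho')$. So $X_{n+1}-X_n$ gains a factor $\e$ every two steps. We apply Lemma \ref{lem:res} to $X_{2N}$.
\end{proof}

We set $u_N^\e=e^{i\phi^\e/\e}U^\e(t,x,\theta^\e/\e)$. Then $\|u^\e_N-\uW\|_{L^\infty}\le C\e$.

\subsection{Whitham speeds and Bloch eigenvalues}

The next lemma is known \cite{BNR,AR}. System \eqref{eq:exact} gives a short proof of it.

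\begin{lem}\label{lem:link}
Let $d=1$ and $w\in\cO$. Then $0$ is an eigenvalue of $\cA_{w,0}$ of algebraic multiplicity four. If the eigenvalues $\nu_1,\dots,\nu_4$ of $\cF'(w)$ are simple, the four eigenvalues of $\cA_{w,\xi}$ near $0$ are $-i\xi(k\nu_j-\omega)+O(\xi^2)$.
\end{lem}

\begin{proof}
We have $\cL_w\partial_{I_a}U_w=\sum_{a'}\partial_{I_a}\Omega_{a'}K_{a'}U_w$ and $2(\partial_{I_a}U_w,K_{a'}U_w)=\delta_{aa'}$. So $\cA_{w,0}$ is nilpotent on the span of the four functions $JK_aU_w$ and $\partial_{I_a}U_w$, and the form $(J\cdot,\cdot)$ is nondegenerate on this span. The orthogonal complement for this form is invariant. By Assumption \ref{ass:waves}, it contains no non-zero element of the kernel. This proves the first claim.

Now take $\e=1$ and linearize \eqref{eq:exact} at the constant solution $(w,0)$. We look for a solution $(\dot w,\dot G)e^{ik\xi(x-\nu t)}$, with $\nu$ bounded and $\xi\ne0$ small. The first equation gives $\dot G=O(\xi)\dot w$, analytically in $(\xi,\nu)$. The second becomes $(\cF'(w)-\nu+O(\xi))\dot w=0$, which has a solution $\dot w\neq0$ for some $\nu=\nu_j+O(\xi)$. Put $\dot S=\dot\kappa/(ik\xi)$. By \eqref{eq:beta}, $\dot\beta=0$, so $(\dot\bU,\dot S)$ solves the linearization of $\mathcal R=0$. In the variable $y=kx-\omega t$, this says that
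\[
e^{i\xi y}\Big(\dot\bU+\sum_a\dot S_aJK_aU_w\Big)
\]
is an eigenfunction of $\cA_{w,\xi}$ with eigenvalue $-i\xi(k\nu-\omega)$. It is not zero: pairing the bracket with $K_aU_w$ and with $JK_aU_w$ recovers $\dot I$ and $\dot S$.
\end{proof}

\section{Stability of the modulated wave}\label{sec:stab}

In this section we prove Theorem \ref{th:smooth}.

\subsection{Co-moving coordinates}

Here $p,k,\mu,\omega$ denote the derivatives of $S^\e$. We use the variables $s=t/\e$ and $y=\theta^\e(t,x)/\e$, and write
\[
u^\e=u_N^\e+v,\qquad v=e^{i\phi^\e/\e}k^{1/2}W(s,y).
\]
Then $\|v\|_{H^1_\e}\simeq\e^{1/2}\|W\|_{H^1}$. Since $\partial_tk+\partial_x\omega=0$, the linearization of \eqref{eq:nls} at $u_N^\e$ becomes $J\partial_sW=\cL^\e W$, with
\[
\cL^\e=-\mu-\tfrac12(\omega D+D\omega)+\tfrac12\big(p+k^{1/2}Dk^{1/2}\big)^2+g'\big(U^\e(t,x,y)\big).
\]
This operator is symmetric on $L^2(\R,\mathrm dy)$. At fixed $y$, $\partial_s=\e(\partial_t+\frac\omega k\partial_x)$ acts on the slow variables only. Hence the coefficients of $\partial_s\cL^\e$ are of size $\e$.

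Let $w_n(s)$ be the value of $w^0$ at the point $(s,y)=(s,2\pi n)$. Then
\begin{equation}\label{eq:slow}
|w_n-w_{n'}|\le C\e|n-n'|,\qquad|\partial_sw_n|\le C\e .
\end{equation}
On $|y-2\pi n|\le4\pi$, the coefficients of $\cL^\e$ and their derivatives differ from those of $\cL_{w_n}$ by at most $C\e$.

\begin{prop}\label{prop:lin}
If $\partial_sW=-J\cL^\e W+\mathsf r$, then for $0\le s\le T/\e$ and $\e$ small,
\[
\|W(s)\|_{H^1}\le\frac C\e\Big(\|W(0)\|_{H^1}+\int_0^s\|\mathsf r\|_{H^1}\Big).
\]
\end{prop}

\subsection{Separation of the phases}

Adding constants to $\phi^\e/\e$ and $\theta^\e/\e$ produces other approximate solutions. Differentiating with respect to these constants, we see that $Z_a=k^{-1/2}(JK_aU^\e)(t,x,y)$ satisfies
\begin{equation}\label{eq:Z}
\|\partial_sZ_a+J\cL^\e Z_a\|_{W^{1,\infty}}\le C\e^N .
\end{equation}
Choose $\chi\in\mathcal C_c^\infty(-2\pi,2\pi)$, equal to $1$ near $0$, such that the translates $\chi_n=\chi(\cdot-2\pi n)$ sum to $1$. For $\psi\in\ell^2(\Z;\R^2)$, set
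\[
\psi^\flat=\sum_n\psi_n\chi_n,\qquad \sE\psi=\sum_a\psi^\flat_aZ_a,\qquad(\delta\psi)_n=\psi_{n+1}-\psi_n .
\]
On $[2\pi n,2\pi(n+1)]$ we have $\partial_y\psi^\flat=(\delta\psi)_n\chi'_{n+1}$. Therefore $\sum_a[\cL^\e,\psi_a^\flat]Z_a=\sN\,\delta\psi$, where $\sN$ is an operator of finite range from sequences to smooth functions.

Given $W$ as in Proposition \ref{prop:lin}, define $\psi$, $V$ and $q$ by
\[
\partial_s\psi=\sE^*(W-\sE\psi),\quad\psi(0)=0,\qquad V=W-\sE\psi,\qquad q=\delta\psi .
\]
By \eqref{eq:Z}, the pair $Y=(q,V)$ solves
\begin{equation}\label{eq:Y}
\partial_sY=\cB^\e Y+(0,\mathsf r+\mathsf r'),\qquad\|\mathsf r'\|_{H^1}\le C\e^N\|\psi\|_{\ell^2},
\end{equation}
where
\[
\cB^\e(q,V)=\big(\delta\sE^*V,\ -J\cL^\e V-\sE\sE^*V-J\sN q\big).
\]
The point is that $\psi$ enters $\cB^\e$ only through its increments $q$. We denote by $\|Y\|_\sigma$ the norm of $\ell^2\times H^\sigma$.

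\subsection{A symmetrizer}

Freezing the parameters means replacing $\cL^\e$ by $\cL_w$ and $Z_a$ by $k^{-1/2}JK_aU_w$. This gives operators $\sE_w$, $\sN_w$, $\cB_w$, which commute with the translation by one period and satisfy $\cL_w\sE_w=\sN_w\delta$. After complexification, the Bloch transform splits them into fibres indexed by $\xi\in\R/\Z$. On a fibre, a sequence is a vector, and $\delta$ is the number $e^{2\pi i\xi}-1$. We call a family of such operators \emph{regular} if its fibres depend smoothly on $(w,\xi)$ as maps from $H^{-\sigma}$ to $H^\sigma$, for every $\sigma$. Thus $\cB_w-\diag(0,-J\cL_w)$ is regular.

\begin{lem}\label{lem:sym}
There are regular families $\mathcal C_w$ and $\mathcal D_w$, defined for $w$ near $\cK$, and $c_0>0$, such that $\cS_w=\diag(0,\cL_w)+\mathcal C_w$ is Hermitian and
\[
\langle\cS_wY,Y\rangle\ge c_0\|Y\|_1^2,\qquad \cS_w\cB_w+\cB_w^*\cS_w=-\mathcal D_w^*\mathcal D_w .
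\]
\end{lem}

\begin{proof}
We work on the fibres and omit the indices $w,\xi$. Note that $\sE$ is injective. Indeed, near $y=0$, $\sE\psi$ coincides with the solution $\sum_a\psi_aZ_a$ of the ordinary differential equation $\cL Z=0$, which vanishes on an interval only if $\psi=0$.

\emph{First step: a conserved form.} We claim that
\begin{equation}\label{eq:EN}
\sE^*\sN=0\qquad\text{at }\xi=0 .
\end{equation}
A constant sequence $q$ comes from $\psi_n=nq$, for which $\psi^\flat=(y/2\pi+m(y))q$ with $m$ periodic. So $\sN q$ is a combination of the functions $\cL(mZ_a)$ and $[\cL,y]Z_a=-J(kP-\omega)Z_a$. The former are orthogonal to $Z_{a'}$ because $\cL Z_{a'}=0$, and the latter by \eqref{eq:orth}. This proves \eqref{eq:EN}.

It follows that $\mathsf Q=\overline\delta^{\,-1}\sE^*\sN$ is smooth in $(w,\xi)$. Set
\[
\cQ(Y)=\langle\cL V,V\rangle+2\Re\langle\sN q,V\rangle+\langle\mathsf Qq,q\rangle .
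\]
This is the form of $\diag(0,\cL)$ plus a regular family. For $\xi\ne0$, we may use the variables $\psi=q/\delta$ and $W=V+\sE\psi$. Then $\cQ(Y)=\langle\cL W,W\rangle$, and $\cB$ becomes the triangular operator
\begin{equation}\label{eq:tri}
(\psi,W)\mapsto(\sE^*W-\sE^*\sE\psi,\ \cA W).
\end{equation}
Hence $\cB$ is skew-Hermitian for $\cQ$. By continuity, this remains true at $\xi=0$.

\emph{Second step: the eigenvalues of $\cB$.} Let $\cB Y=\zeta Y$, with $Y\ne0$ and $(\zeta,\xi)\ne(0,0)$. There is a $\psi$ with $\delta\psi=q$ and $\zeta\psi=\sE^*V$. Then $W=V+\sE\psi$ satisfies $\cA W=\zeta W$ and $\cQ(Y)=\langle\cL W,W\rangle$. If $W=0$, then $\zeta$ is an eigenvalue of the negative definite matrix $-\sE^*\sE$. Otherwise, Assumption \ref{ass:stab} gives $\cQ(Y)\ne0$, so that $\zeta\in i\R$.

In particular, $\cQ$ is definite on the eigenspace of such an imaginary eigenvalue. This eigenvalue is semisimple, because $Y=(\cB-\zeta)Y'$ and $(\cB-\zeta)Y=0$ imply $\cQ(Y)=0$.

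\emph{Third step: local normal forms.} Fix $(w_0,\xi_0)$ and an eigenvalue $\zeta_0$ of $\cB$ at this point. For nearby $(w,\xi)$, consider the spectral subspace of the eigenvalues close to $\zeta_0$. We claim that it has a smooth basis in which the matrix $\mathcal M$ of $\cB$ satisfies
\begin{equation}\label{eq:M}
\mathcal M+\mathcal M^*=-\mathcal D_0^*\mathcal D_0,\qquad\mathcal D_0\text{ smooth}.
\end{equation}
If $\zeta_0<0$, choose a basis in which $\mathcal M+\mathcal M^*$ is negative definite, and take a square root. If $\zeta_0\in i\R$ and $(\zeta_0,\xi_0)\ne(0,0)$, take an orthonormal basis for $\pm\cQ$; then $\mathcal D_0=0$.

There remains the case $(\zeta_0,\xi_0)=(0,0)$. By \eqref{eq:tri} and Lemma \ref{lem:link}, the subspace has dimension four. At $\xi=0$, the four functionals $q_a$ and $\langle V,JZ_a\rangle$ vanish on the range of $\cB$, by \eqref{eq:orth} and \eqref{eq:EN}. So $\ker\cB$ has dimension four, and $\mathcal M=0$ at $\xi=0$ for every $w$. Write $\mathcal M=-i\xi\mathcal M'$. By Lemma \ref{lem:link}, the eigenvalues of $\mathcal M'$ at $\xi=0$ are the distinct numbers $k\nu_j-\omega$. Hence $\mathcal M'$ is smoothly diagonalizable. Its eigenvalues are real by the second step, and again $\mathcal D_0=0$.

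\emph{Fourth step: coercivity.} At $(w_0,\xi_0)$, let $\Pi_R$ be the spectral projector of $\cB$ for $|\zeta|\le R$. If $\Pi_RY=0$ for every $R$, then $Y=0$. Indeed, $\cB$ is a bounded perturbation of a skew-adjoint operator with $O(\sqrt R)$ eigenvalues in $|\zeta|\le R$. Its resolvent therefore tends to zero on a sequence of circles whose radii tend to infinity. The entire function $(\zeta-\cB)^{-1}Y$ then vanishes by the maximum principle.

We deduce that $\cQ$ is positive definite on $\ker\Pi_R$ for some $R$. Otherwise there would be $Y_R\in\ker\Pi_R$ with $\|Y_R\|_0=1$ and $\cQ(Y_R)\le0$. Since $\cQ(Y)\ge c\|Y\|_1^2-C\|Y\|_0^2$, a subsequence would converge for $\|\cdot\|_0$ to a unit vector annihilated by every $\Pi_R$.

Fix such an $R$. For $(w,\xi)$ near $(w_0,\xi_0)$, let $\Gamma Y$ be the list of the coordinates of the spectral components of $Y$ in the bases of the third step, for all $|\zeta_0|\le R$. Then $\Gamma\cB=\mathcal M\Gamma$, with $\mathcal M$ as in \eqref{eq:M}. The entries of $\Gamma$ are pairings with generalized eigenvectors of $\cB^*$, which are smooth by ellipticity.

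Since $\cQ$ is positive definite on $\ker\Gamma$, the same compactness argument shows that $\cQ(Y)+M|\Gamma Y|^2\ge c\|Y\|_1^2$ at $(w_0,\xi_0)$ for $M$ large. This persists in a neighbourhood. There, this form has all the required properties, with $\mathcal D=\sqrt M\,\mathcal D_0\Gamma$. Finally, we glue finitely many such forms with a smooth partition $\sum_\alpha\vartheta_\alpha(w,\xi)^2=1$ near $\cK\times\R/\Z$, and let $\mathcal D$ be the column of the $\vartheta_\alpha\mathcal D_\alpha$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lin}}

Let $\mathbf 1_n$ be the multiplication by $\chi_n$ on functions, and the restriction to the site $n$ on sequences. Let $a_w$ be a regular family. Its smoothness in $\xi$ implies that $\mathbf 1_na_w\mathbf 1_{n'}$ and its $w$-derivatives are $O((1+|n-n'|)^{-m})$ from $H^{-\sigma}$ to $H^\sigma$, for all $m$ and $\sigma$. We say that an operator $a^\e(s)$ \emph{has symbol} $a$ if, in the same norms,
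\[
\|\mathbf 1_n(a^\e(s)-a_{w_n(s)})\mathbf 1_{n'}\|\le C\e(1+|n-n'|)^{-m}.
\]
Only finitely many $m$ and $\sigma$ will be used. Inserting $\sum_{n''}\mathbf 1_{n''}=1$ between factors and using \eqref{eq:slow}, one obtains the following rules.
\begin{itemize}
\item $\Op(a)\coloneqq\sum_n\mathbf 1_na_{w_n}$ has symbol $a$, and $\partial_s\Op(a)$ has norm $O(\e)$.
\item If $a^\e$ and $\tilde a^\e$ have symbols $a$ and $\tilde a$, then $a^\e\tilde a^\e$, $(a^\e)^*$, $\cL^\e a^\e$ and $a^\e\cL^\e$ have symbols $a\tilde a$, $a^*$, $\cL a$ and $a\cL$.
\item An operator with symbol $0$ has norm $O(\e)$, by Schur's test.
\end{itemize}
By construction, $\cB^\e-\diag(0,-J\cL^\e)$ has symbol $\cB-\diag(0,-J\cL)$. Set
\[
\cS^\e=\diag(0,\cL^\e)+\tfrac12\big(\Op(\mathcal C)+\Op(\mathcal C)^*\big).
\]
In $\cS^\e\cB^\e+(\cB^\e)^*\cS^\e+\Op(\mathcal D)^*\Op(\mathcal D)$, the two terms $\mp\cL^\e J\cL^\e$ cancel exactly. By Lemma \ref{lem:sym}, the sum of the other terms has symbol $0$. Hence
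\begin{equation}\label{eq:diss}
2\Re\langle\cS^\e\cB^\e Y,Y\rangle+\langle(\partial_s\cS^\e)Y,Y\rangle\le C\e\|Y\|_1^2 .
\end{equation}

Next, take a partition $\sum_j\vartheta_j(y)^2=1$ of $\R$ at scale $\e^{-1/2}$, acting on sequences through the values $\vartheta_j(2\pi n)$. Commuting $\cS^\e$ with the $\vartheta_j$, and then freezing $w$ on the support of each of them, produces a total error $O(\e^{1/2})\|Y\|_1^2$. Lemma \ref{lem:sym} therefore gives $\langle\cS^\e Y,Y\rangle\ge\frac{c_0}2\|Y\|_1^2$ for $\e$ small.

Let $\mathcal H=\langle\cS^\e Y,Y\rangle+\e^2\|\psi\|_{\ell^2}^2$. From \eqref{eq:Y}, \eqref{eq:diss} and $\partial_s\psi=\sE^*V$, we get
\[
\partial_s\mathcal H\le C\e\mathcal H+C\mathcal H^{1/2}\|\mathsf r\|_{H^1},\qquad\mathcal H(0)\le C\|W(0)\|_{H^1}^2 .
\]
Since $\|W\|_{H^1}\le C\e^{-1}\mathcal H^{1/2}$, Gronwall's lemma proves the proposition for smooth solutions. The general case follows by density.\qed

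\subsection{Proof of Theorem \ref{th:smooth}}

The function $u_N^\e$ is bounded and bounded away from zero. So the equation for $v$ has a unique local solution in $H^1$, which can be continued as long as $\|W\|_{H^1}$ is small. The function $W$ solves the equation of Proposition \ref{prop:lin} with
\[
\|\mathsf r\|_{H^1}\le C\|W\|_{H^1}^2+C\e^{N-1/2},\qquad \|W(0)\|_{H^1}\le C\e^{7/2}.
\]
Let $\mathsf m(s)=\sup_{[0,s]}\|W\|_{H^1}$. As long as $\mathsf m\le\e^{9/4}$ and $s\le T/\e$, we have
\[
\mathsf m\le C\e^{-1}\|W(0)\|_{H^1}+C\e^{N-5/2}+C\e^{1/4}\mathsf m .
\]
The last term is absorbed, and $\mathsf m\le C\e^{5/2}$. By continuity, these bounds hold up to $s=T/\e$. Going back to $v$ gives the $H^1_\e$ estimate. Finally, \eqref{eq:main} follows from $\|v\|_{L^\infty}\le C\mathsf m$.\qed

\section{The analytic framework}\label{sec:analytic}

We now prove Theorem \ref{th:analytic}. As in \cite{Ge}, an exponentially small residual will compensate for an exponential growth. To reach such a residual, we perform a number of steps of order $1/\e$ in the scheme, as in A.~I.~Neishtadt's averaging method \cite{Ne}.

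\subsection{Analytic functions}

Fix $r>0$ small, let $M\ge1$, and set $\mathsf d(t,x)=r-M|t|-|\Im x|$. For $0\le h\le r/2$ and $z$ holomorphic on $\{\mathsf d>h\}$, we use the following variant of the norm in \cite{Wa}:
\[
\|z\|_h=\sup_{\mathsf d>h}\,(1+|\Re x|)^d\big(|z|+(\mathsf d-h)^{1/2}|\nabla_xz|\big).
\]
For $G$, the modulus is the norm of $H^\sigma(\T)$, where $\sigma>d/2+3$ is a fixed integer. These are algebra norms, uniformly in $h$. Cauchy's formula gives
\begin{equation}\label{eq:cauchy}
\|\nabla_{t,x}z\|_{h+\ell}\le C_M\,\ell^{-1}\|z\|_h .
\end{equation}

\begin{lem}\label{lem:CK}
If $M$ is large, then $\|\mathcal GR\|_h\le\|R\|_h$ for all $h\in[0,r/2]$.
\end{lem}

\begin{proof}
For $m=1,2$, Cauchy's formula in $x$ gives
\[
|\nabla_x^mR|\le C(1+|\Re x|)^{-d}(\mathsf d-h)^{1/2-m}\|R\|_h,
\]
with $C$ independent of $M$. Along the segment from $t$ to $0$, $\mathsf d$ increases at the rate $M$. Hence $\|\int_0^t\divg R\|_h\le CM^{-1}\|R\|_h$. The equation $z=\int_0^t\divg(R-\cF'(w^0)z)$ is then solved by a Neumann series.
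\end{proof}

\subsection{Convergence of the scheme}

We fix such an $M$. Suppose that $\|X\|_h,\|\tilde X\|_h\le\eta$, with $\eta$ small, and let $\ell\ge\e$. By Lemma \ref{lem:cell}, $\|\bU(X)-\bU(\tilde X)\|_h\le C\|X-\tilde X\|_h$. In $\e\cT\bU$ and in $\e B$, each derivative comes with a factor $\e$. So \eqref{eq:cauchy} and Lemma \ref{lem:CK} show that $(z',G')=\Phi(X)-\Phi(\tilde X)$ satisfies
\[
\|G'\|_{h+\ell}\le C\frac\e\ell\|X-\tilde X\|_h,\qquad
\|z'\|_{h+\ell}\le C\Big(\eta+\frac\e\ell\Big)\|z-\tilde z\|_h+C\|G-\tilde G\|_h .
\]
Let $[X]_h=\|z\|_h+\Lambda\|G\|_h$. We choose $\Lambda$ large, $\eta$ small, and then $\ell=L\e$ with $L$ large. This yields
\[
[\Phi(X)-\Phi(\tilde X)]_{h+\ell}\le\tfrac12[X-\tilde X]_h .
\]
Since $w^0$ is holomorphic on a larger domain, \eqref{eq:first} holds for the norm $\|\cdot\|_0$. By induction,
\[
[X_{n+1}-X_n]_{(n-1)\ell}\le C\e^22^{-n},\qquad1\le n\le n_*\coloneqq\lfloor r/(2L\e)\rfloor .
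\]
In particular, the iterates remain in the ball of radius $\eta$. They are real for real $(t,x)$.

Let $T_0=\min(T,r/4M)$. On $[0,T_0]\times\R^d$ we have $\mathsf d\ge3r/4$, so Cauchy's formula bounds all the derivatives there. Lemma \ref{lem:res} thus applies to $X_{n_*}$ on $[0,T_0]$, with $\varrho=e^{-c_1/\e}$ for some $c_1>0$.

\subsection{Proof of Theorem \ref{th:analytic}}

Let $u_{\rm a}=e^{i\phi^\e/\e}U^\e(t,x,\theta^\e/\e)$, so that $\|u_{\rm a}-\uW\|_{L^\infty}\le C\e$. Solve \eqref{eq:nls} with datum $u_{\rm a}(0)$, and write $u^\e=u_{\rm a}+v$. In the variables $(s,x')=(t,x)/\e$, the function $u_{\rm a}$ is bounded in $\mathcal C^{\sigma}$ and bounded away from zero. As long as $v$ is small in $H^{\sigma-1}(\mathrm dx')$, we therefore have
\[
\partial_s\|v\|_{H^{\sigma-1}}\le C_1\|v\|_{H^{\sigma-1}}+C\e^{-d/2}e^{-c_1/\e}.
\]
Take $T_1=\min(T_0,c_1/2C_1)$. Then $v$ exists for $t\le T_1$, and $\|v\|_{H^{\sigma-1}}\le C\e^{-d/2}e^{-c_1/2\e}$. Since $H^{\sigma-1}\subset\mathcal C^2_b$, the theorem follows.\qed

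\section{Assumptions on the waves}\label{sec:small}

This section proves Theorem \ref{th:small}. Related small amplitude expansions of the modulation system are given in \cite{BMR,AR}, and the cubic equation is treated by energy arguments in \cite{GH}. By Galilean invariance, $U_w$ and $\cL_w$ do not depend on $p$, and
\[
H=\tfrac12|p|^2\rho+p\cdot k\,A+H_0(\rho,A,k).
\]
We may thus take $p=0$. All the estimates below are uniform for $(\rho,k)\in\overline\Sigma$.

\subsection{Existence and nondegeneracy}

At $U=\sqrt\rho$ and $\mu=f(\rho)$, the operator $\cL$ couples the Fourier modes $\pm n$, $n\ge1$, of a symmetric function through the matrix
\[
\begin{pmatrix}2bn^2+c^2-n\omega&c^2\\c^2&2bn^2+c^2+n\omega\end{pmatrix}.
\]
Its determinant is $\varpi(\rho,nk)^2-n^2\omega^2$. For $\omega=\varpi(\rho,k)$, it vanishes only if $n=1$. A vector $V$ of the kernel has $|\widehat V(-1)|<|\widehat V(1)|$, so that $(DV,V)>0$. This is the transversality condition of the Crandall--Rabinowitz theorem \cite{CR}, which we apply in the unknowns $(U,\mu)$, with the constraint $(U,U)=\rho$ and the parameter $\omega$.

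We obtain an analytic curve $a\mapsto(U,\mu,\omega)$ of symmetric waves, which is a regular zero set for $a\ne0$. Changing $a$ into $-a$ translates $U$ by $\pi$. Since $A=A_2a^2+O(a^4)$ with $A_2>0$, the functions $\mu$, $\omega$ and $H_0$ are analytic in $A$ up to $A=0$. We take $a>0$ to define $U_w$.

To check nondegeneracy, split $V$ into its symmetric and antisymmetric parts. The symmetric part and $\dot\Omega$ form a tangent vector to the curve along which $A$ is stationary. They vanish because $\partial_aA\ne0$. On antisymmetric functions, the off-diagonal entries of the matrix change sign, and the constant $J\sqrt\rho$ lies in the kernel. So $\ker\cL$ has dimension two on this space at $a=0$. For $a\ne0$ small it is therefore spanned by $JU$ and $\partial_yU$. Assumption \ref{ass:waves} follows.

\subsection{Hyperbolicity}

From now on, $d=1$ and $k,c^2,\mathfrak h>0$. We first expand $H_0$. Write $U=\sqrt{\rho(1+\eta)}\,e^{i\alpha}$ with $\langle\eta\rangle=0$, and let $\tau=\langle(1+\eta)^{-1}\rangle-1$. Minimizing over the periodic function $\alpha$ at fixed $A$ shows that $H_0-F(\rho)$ is a critical value of
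\[
\frac{k^2A^2}{2\rho}\Big(1+\frac1\tau\Big)+\rho E(\eta),\qquad
E(\eta)=\Big\langle\frac{b\,\eta'^2}{2(1+\eta)}+\frac{c^2\eta^2}2+\frac{\rho^2f''\eta^3}6+\frac{\rho^3f'''\eta^4}{24}+O(\eta^5)\Big\rangle .
\]
Let $e_1=(c^2+b)/2$ and $\gamma=(\rho^2f''+3c^2)/6$. For $\eta=a\cos y+a_2a^2\cos2y+O(a^3)$, we find
\[
E-e_1\tau=a^4\Big(\frac34ba_2^2+\frac34\gamma a_2+\frac{\rho^3f'''}{64}-\frac{3c^2}{16}-\frac b8\Big)+O(a^5).
\]
Stationarity gives $a_2=-\gamma/2b$. Since $\tau=a^2/2+O(a^4)$, we get $E=e_1\tau+e_2\tau^2+o(\tau^2)$ along the curve, where
\[
e_2=\frac{\rho^3f'''}{16}-\frac{3c^2}4-\frac b2-\frac{3\gamma^2}{4b}.
\]
Stationarity in $\tau$ then gives $\tau\sim kA/(\rho\sqrt{2e_1})$, and
\[
H_0=F(\rho)+\varpi A+\tfrac12h_2A^2+O(A^3),\qquad h_2=\frac{k^2}\rho\Big(1+\frac{e_2}{e_1}\Big).
\]
The number $h_2$ is the first term of \eqref{eq:index}.

In the variables $(\rho,p,A,k)$, at $p=0$,
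\[
\cF'=\begin{pmatrix}0&\rho&k&A\\H_{\rho\rho}&0&H_{\rho A}&H_{\rho k}\\H_{\rho k}&A&H_{Ak}&H_{kk}\\H_{\rho A}&k&H_{AA}&H_{Ak}\end{pmatrix}.
\]
At $A=0$ its eigenvalues are $\pm c$, $\varpi_k$, $\varpi_k$, and $c<\varpi/k<\varpi_k$. For $\nu$ near $\varpi_k$, eliminate the first two unknowns from $(\cF'-\nu)\dot w=0$. Since $H_{\rho k}=O(A)$, the condition becomes that $\nu$ is an eigenvalue of
\[
\begin{pmatrix}\varpi_k+O(A)&A\varpi_{kk}+O(A^2)\\\mathfrak h+O(A+|\nu-\varpi_k|)&\varpi_k+O(A)\end{pmatrix}.
\]
Hence
\begin{equation}\label{eq:split}
\nu=\varpi_k\pm\sqrt{A\varpi_{kk}\mathfrak h}+O(A).
\end{equation}
Since $\varpi_{kk}>0$, the four eigenvalues are real and distinct for $A>0$ small.

\subsection{Bloch eigenvalues near the origin}

At $a=0$, the eigenfunctions of $\cA_\xi$ are combinations of modes $e^{ijy}$ with $j\in\xi+\Z$. Omitting the argument $\rho$, the eigenvalues are
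\begin{equation}\label{eq:bog}
\zeta_\pm(j)=-i\big(\pm\varpi(jk)-j\varpi(k)\big).
\end{equation}
They vanish only for $j=0$, for $(+,1)$ and for $(-,-1)$. So $\cA_\xi$ has exactly four eigenvalues near $0$ when $(\xi,a)$ is small. Their characteristic polynomial is analytic in $(\xi,a)$ and even in $a$.

Write these eigenvalues as $-i\xi(k\nu-\omega)$. By Lemma \ref{lem:link}, the four numbers $\nu$ tend to the Whitham speeds as $\xi\to0$, for each small $a\ne0$. Hence they are the roots of a monic quartic whose coefficients are analytic in $(\xi,a)$. These coefficients are real, because the spectrum is invariant under $\zeta\mapsto-\overline\zeta$.

The roots near $\pm c$ are simple, hence real. Let $\mathfrak d(\xi,a)$ be the squared difference of the two other roots. It is real analytic and even in $a$. By \eqref{eq:bog} and \eqref{eq:split},
\[
\mathfrak d(\xi,a)=(k\varpi_{kk})^2\xi^2+4A_2\varpi_{kk}\mathfrak h\,a^2+o(\xi^2+a^2).
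\]
So, for $(\xi,a)$ small with $\xi\neq0$, the four eigenvalues are simple and imaginary. They are not zero, since $c<\varpi/k<\varpi_k$. If $W$ is one of the eigenfunctions, then $\cL W$ is the corresponding eigenfunction of the adjoint operator. Simplicity then gives $\langle\cL W,W\rangle\neq0$. For $\xi=0$, the four eigenvalues vanish by Lemma \ref{lem:link}.

\subsection{The rest of the spectrum}

Suppose that Assumption \ref{ass:stab} fails along a sequence $a_n\to0$. Let $W_n$ be eigenfunctions of zero energy, normalized in $L^2(0,2\pi)$, with $(\zeta_n,\xi_n)\neq(0,0)$. The vanishing of the energy bounds $W_n$ in $H^1$. The equation then bounds $\zeta_n$, and bounds $W_n$ in $H^2$. Along a subsequence, we obtain an eigenfunction of zero energy at $a=0$. Its eigenvalue $\zeta$ is not zero: otherwise $\xi_n\to0$ by \eqref{eq:bog}, which contradicts the previous subsection.

For $j\ne0$, the mode of eigenvalue $\zeta_\pm(j)$ has the energy
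\[
\frac{\pm\varpi(jk)-j\varpi(k)}{\pm\varpi(jk)}\int_0^{2\pi}\Big((2bj^2+2c^2)|W_1|^2+2bj^2|W_2|^2\Big),
\]
where $W_1,W_2$ are its two components. Distinct values of $j$ are orthogonal for the energy. So an eigenfunction of zero energy requires $\zeta=\zeta_+(j)=\zeta_-(j')$ with $j,j'\ne0$, that is,
\[
\varpi(jk)+\varpi((n-j)k)=n\,\varpi(k),\qquad n=j-j'\in\Z .
\]
This is impossible for $n\le0$. For $n=1$, the left-hand side is strictly convex in $j$, so the only solutions are $j=0$ and $j'=0$, which are excluded. For $n\ge2$, it is at least $2\varpi(nk/2)\ge n\varpi(k)$, with equality only if $n=2$ and $j=1$. In that case $\zeta=0$. This contradiction completes the proof of Theorem \ref{th:small}.\qed

\end{document}
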